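\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}

\title[The homotopy type of the space of initial data]{The homotopy type of the space of solutions of the Einstein constraint equations}
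\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the space of vacuum initial data sets on a closed orientable 3-manifold has contractible components, and we count them. There is one if the cosmological constant is negative. Otherwise there are $2^a$, where $a$ is the number of aspherical prime summands. (For zero cosmological constant we leave out stationary data, which can only exist on flat manifolds and torus bundles.) No condition is imposed on the mean curvature. We also obtain $2^a$ contractible components for data satisfying the strict dominant energy condition, and for asymptotically flat vacuum data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed, connected, orientable 3-manifold. An \emph{initial data set} on $M$ is a pair $x=(g,k)$ consisting of a Riemannian metric and a symmetric 2-tensor. Its energy and momentum densities are
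\[
\mu=\tfrac12\big(R_g+(\tr k)^2-|k|^2\big),\qquad J=\dv k-d\tr k .
\]
Given $\Lambda\in\R$, the vacuum constraint equations read $\Phi(x)=0$, where $\Phi(x)=(\mu-\Lambda,J)$. Their solutions form the phase space of general relativity. Its local structure is a classical subject \cite{Mo,AMM}. This article determines its global topology.

Earlier results on vacuum data concern constant mean curvature $\tr k$, where the conformal method reduces the problem to one about scalar curvature. Following work of Smith and Weinstein \cite{SW}, Marques \cite{Ma} proved that the \emph{maximal} ($\tr k=0$) asymptotically flat solutions on $\R^3$ form a path-connected space; see \cite{HiL} for the exterior of a ball. Bamler and Kleiner \cite{BK} showed that the space of positive scalar curvature (PSC) metrics on $M$ is empty or contractible. Carlotto and Li \cite{CL} extended that theorem to manifolds with boundary and deduced the contractibility of spaces of maximal asymptotically flat solutions. On closed manifolds, Gicquaud and Gl\"ockle \cite{GG} recently used families of constant mean curvature solutions to find non-trivial homotopy groups in dimensions $n\ge6$. They asked whether, in dimension three, the whole space of vacuum data is contractible when $M$ admits a PSC metric. The difficulty is that no parametrisation of the solutions is known once $\tr k$ is arbitrary.

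We answer this question, and treat every topology. Write
\[
M=M_0\,\#\,N_1\,\#\cdots\#\,N_a ,
\]
where the $N_i$ are aspherical and $M_0$ is a connected sum of spherical space forms and copies of $S^2\times S^1$. By the work of Schoen--Yau, Gromov--Lawson and Perelman, $M$ admits a PSC metric if and only if $a=0$ (see \cite{GL,Ma}).

Call a solution $x$ \emph{stationary} if the kernel of the adjoint $D\Phi_x^*$ contains a non-zero pair $(N,Z)$ with $N\ge|Z|$ everywhere. By \cite{Mo}, this means that its development has a Killing field which is causal along all of $M$. Let $\cV_\Lambda(M)$ be the space of non-stationary solutions. By Theorem \ref{thm:improve} below, $\cV_\Lambda(M)$ is the space of \emph{all} solutions, unless $\Lambda=0$ and $M$ is a flat manifold or a torus bundle over the circle.

\begin{theorem}\label{thm:main}
If $\Lambda\ge0$, then $\cV_\Lambda(M)$ has exactly $2^a$ connected components, and each of them is contractible. If $\Lambda<0$, then $\cV_\Lambda(M)$ is non-empty and contractible.

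In particular, if $M$ admits a PSC metric, the space of all solutions of the vacuum constraint equations on $M$ is contractible, for every $\Lambda$.
\end{theorem}

Informally, when $\Lambda\geq0$ each aspherical summand either expands or contracts. The $a$ choices are independent, and they are the only homotopy invariants.

The proof has three building blocks. The first and main one concerns the strict dominant energy condition. Set
\[
\cD_\Lambda(M)=\{(g,k):\mu-|J|>\Lambda\},\qquad \cD(M)=\cD_0(M).
\]
Gl\"ockle introduced index-theoretic methods to study $\cD(M)$ \cite{G1}, and proved that it has at least two components when $M$ is enlargeable \cite{G2}.

\begin{theorem}\label{thm:DEC}
The space $\cD(M)$ has exactly $2^a$ components, and each of them is contractible.
\end{theorem}

In Section \ref{sec:jang} we turn the Jang reduction of Schoen and Yau \cite{SY} into a \emph{homotopy inside} $\cD(M)$. It ends at umbilic data $(g,hg)$ whose scalar curvature is positive on a very wide band around $\{h=0\}$. The homotopy is built on $M\times\R$ and brought back to $M$ by Kaluza--Klein reduction. We never pass to the limit in the regularised Jang equation, so horizons may appear and disappear along a family. In Section \ref{sec:spheres} we cut the band along minimal spheres and apply \cite{BK} to the pieces.

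The second block replaces matter by gravitational waves, continuously in families. A pair $(m,j)$ of a function and a 1-form is called \emph{timelike} for $g$ if $m>|j|_g$ everywhere.

\begin{theorem}\label{thm:waves}
Let $S$ be a separable metric space, $\e:S\to[0,1]$ a continuous function, and $x_s=(g_s,k_s)$ a family of initial data sets. Suppose that $\Phi(x_s)=\e(s)^2T_s+T'_s$ for families $T_s,T_s'$, with $T_s$ timelike for $g_s$ for all $s$. Then there is a family $y_s$ such that:
\begin{enumerate}
\item $\Phi(y_s)=T'_s$ for all $s$;
\item $y_s=x_s$ if $\e(s)=0$, and $D\Phi_{y_s}^*$ is injective if $\e(s)>0$.
\end{enumerate}
The metric of $y_s$ can be taken arbitrarily $C^0$-close to $g_s$.
\end{theorem}

That high-frequency waves imitate matter goes back to Isaacson \cite{Is} and Burnett \cite{Bu}. Touati \cite{To} constructed such solutions of the constraints. What we need in addition is continuity up to $\e=0$, also at singular points of the solution space. The third block lets us enter $\cD_\Lambda(M)$ from the vacuum.

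\begin{theorem}\label{thm:improve}
A solution $x$ is non-stationary if and only if $D\Phi_x(z)$ is timelike for some smooth variation $z$. If stationary solutions exist, then $\Lambda=0$ and $M$ is a flat manifold or a torus bundle over the circle.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The rescaling $(c^2g,ck)$ multiplies $\mu-|J|$ by $c^{-2}$. Hence, for $\Lambda>0$, the inclusion $\cD_\Lambda\subset\cD$ is a weak homotopy equivalence. For $\Lambda<0$, so is the inclusion of $\cD_\Lambda$ in the convex set of all data. Since $\cD_\Lambda$ is open in a Fr\'echet space, its components are therefore contractible, and their number is $2^a$ if $\Lambda\geq0$ and one if $\Lambda<0$.

The condition on $z$ in Theorem \ref{thm:improve} is convex in $z$ and open in $x$. A partition of unity gives a continuous choice $z_y$, $y\in\cV_\Lambda$. After multiplying it by a small positive function of $y$, we have
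\[
\Phi(y+\e^2z_y)=\e^2T_{y,\e},\qquad T_{y,\e}=\int_0^1D\Phi_{y+r\e^2z_y}(z_y)\,dr\quad\text{timelike for }\e\in[0,1].
\]
Let $\mathcal C$ be a component of $\cD_\Lambda$ and put $\cV'=\{y\in\cV_\Lambda:y+z_y\in\mathcal C\}$. This set is open and closed. It remains to see that it is non-empty and contractible.

Pick $x\in\mathcal C$. Apply Theorem \ref{thm:waves} to the constant family $x$ over $t\in[0,1]$, with $\e=t$, $T=\Phi(x)$ and $T'=(1-t^2)\Phi(x)$. We get a path $y_t$ from $x$ to some $y_1\in\cV_\Lambda$, along which $\Phi(x)$ remains timelike. Thus $y_t\in\mathcal C$ for $t<1$. For $(t,r)\ne(1,0)$ near $(1,0)$, with $r\ge0$, the pair $\Phi(y_t+rz_{y_1})$ is a non-trivial non-negative combination of two timelike pairs. It follows that $y_1\in\cV'$.

Next join $y\in\cV'$ to $y+z_y$ by $y+\e^2z_y$. Continue to $y_1+z_{y_1}$ by a contraction of $\mathcal C$, with $\e=1$, and then to $y_1$ by $y_1+\e^2z_{y_1}$. This is a family over $S=\cV'\times[0,3]$ with $\e=0$ at both ends. Theorem \ref{thm:waves}, with $T'=0$, turns it into a contraction of $\cV'$.
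\end{proof}

Our methods also apply to isolated systems. Let $M_\infty$ be $M$ minus a point, and let $\cV^{AF}(M)$ be the space of asymptotically flat solutions on $M_\infty$ with $\Lambda=0$, in the topology specified below.

\begin{theorem}\label{thm:AF}
The space $\cV^{AF}(M)$ has exactly $2^a$ components, and each of them is contractible. In particular, the space of all asymptotically flat vacuum data on $\R^3$ is contractible.
\end{theorem}

Thus, in the absence of a boundary, the contractibility found in \cite{CL} needs no maximality assumption. We do not treat data with boundary.

\medskip\noindent\textbf{Notation and conventions.}
All data are smooth, spaces of tensors on $M$ carry the $C^\infty$ topology, and families are continuous. We use that an open subset of a Fr\'echet space is an absolute neighborhood retract (ANR), and that a weakly contractible ANR is contractible \cite{Pa}.

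On $M_\infty=M\setminus\{o\}$ we fix a chart $\xi$ centred at $o$, use $\xi/|\xi|^2$ as coordinates at infinity, and fix a metric $\mathring g$ which is Euclidean in them. We fix $p>3$ and $q\in(\frac12,1)$. Data are \emph{asymptotically flat} if $g-\mathring g\in W^{n,p}_{-q}$ and $k\in W^{n,p}_{-q-1}$ for all $n$. These weighted Sobolev norms, with the conventions of \cite{Ba}, define the topology.

For a function $u>0$, the data $(u^4g,u^2k)$ have densities
\begin{equation}\label{eq:conf}
u^{-5}(\mu u-4\Delta u),\qquad u^{-3}\big(uJ+4k(\nabla u,\cdot)\big).
\end{equation}

\section{The Jang reduction as a homotopy}\label{sec:jang}

For $\tau\in(0,1]$ we use the following variant of the regularised Jang equation:
\begin{equation}\label{eq:jang}
\Big(g^{ij}-\frac{f^if^j}{1+|df|^2}\Big)\Big(\nabla_i\nabla_jf+\sqrt{1+|df|^2}\,k_{ij}\Big)=\tau f .
\end{equation}
Its regularising term differs from that of \cite{SY} by a factor $\sqrt{1+|df|^2}$, which is dictated by Lemma \ref{lem:null}.

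\begin{proposition}\label{prop:umbilic}
Let $x_s$ be a family in $\cD(M)$ over a compact space. Then \eqref{eq:jang} has a unique solution $f_s$, which is continuous in $s$. There is a constant $C$ such that, for all sufficiently small $\tau$, the family is homotopic in $\cD(M)$ to a family $(\hat g_s,h_s\hat g_s)$ with the following properties, all taken with respect to $\hat g_s$:
\begin{enumerate}
\item $|\Rm|\le C$, and the injectivity radius is at least $1/C$;
\item $|df_s|+|\nabla^2f_s|\le C$, and $\vol\{|f_s-c|\le1\}\le C$ for all $c\in\R$;
\item $h_s=\tau m_sf_s$, where $m_s>0$ and $m_s+|dm_s|\le C$;
\item $R+6h_s^2\ge1/C$.
\end{enumerate}
\end{proposition}

The essential point is that $C$ does not depend on $\tau$. We work with data $(G,K)$ on $M\times\R$ which are invariant under translation of the coordinate $u\in\R$. Their densities $\mu_G,J_G$ are defined by the same formulae as on $M$. The first lemma is the classical Kaluza--Klein reduction.

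\begin{lemma}\label{lem:KK}
Write $G=\bar g+\psi^2(du+\mathcal A)^2$, where $\mathcal A$ is a 1-form on $M$. Let $e=\partial_u/\psi$ and $\kappa=K(e,e)$, and let $\bar k$ be the restriction of $K$ to $e^\perp\cong TM$. If $\mu_G>|J_G|$, then
\[
(g',k')=\big(\psi\bar g,\ \psi^{1/2}(\bar k+\tfrac12\kappa\bar g)\big)
\]
lies in $\cD(M)$, and its energy density satisfies $\psi\mu'\ge\mu_G$.
\end{lemma}

\begin{proof}
Put $\ell=\log\psi$, $\Omega=\psi\,d\mathcal A$ and $E=K(e,\cdot)|_{e^\perp}$. Use $\bar g$ for all norms and operators, with $|\Omega|^2=\Omega_{ij}\Omega^{ij}$. Then $R_G=R_{\bar g}-2\Delta\ell-2|d\ell|^2-\frac14|\Omega|^2$ and
\[
J_G|_{e^\perp}=\dv\bar k-d(\tr\bar k+\kappa)+\bar k(\nabla\ell,\cdot)-\kappa\,d\ell-\Omega(\cdot,E).
\]
Together with \eqref{eq:conf}, this gives
\begin{align*}
\psi\mu'&=\mu_G+\tfrac34(\kappa^2+|d\ell|^2)+\tfrac18|\Omega|^2+|E|^2,\\
\psi^{1/2}J'&=J_G|_{e^\perp}+\tfrac32\kappa\,d\ell+\Omega(\cdot,E).
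\end{align*}
Now use $|\Omega(\cdot,E)|\le|\Omega||E|/\sqrt2\le\frac18|\Omega|^2+|E|^2$.
\end{proof}

Next we decompose invariant data along the level sets of $u$:
\[
G=\phi^2du^2+\gamma_{ij}(dx^i+Y^idu)(dx^j+Y^jdu).
\]
From now on, norms and operators in this section refer to $\gamma$. The level sets have unit normal $\nu=(\partial_u-Y)/\phi$, second fundamental form $A=-L_Y\gamma/(2\phi)$ and mean curvature $H=\tr A$. Let $b$ and $w$ be the tangential parts of $K$ and $K(\nu,\cdot)$, and put $P=\tr b$ and $K_\nu=K(\nu,\nu)$. The Gauss and Riccati equations, and the splitting of $\dv_G K$, give
\begin{equation}\label{eq:split}
\begin{aligned}
2\mu_G&=R_\gamma-2\phi^{-1}\Delta\phi-2\nu(H)-|A|^2-H^2+P^2+2PK_\nu-|b|^2-2|w|^2,\\
J_G(\nu)&=\dv w+2\langle w,d\log\phi\rangle+HK_\nu-\langle A,b\rangle-\nu(P),\\
\phi J_G^{\top}&=-L_Yw+\phi Hw+\dv(\phi b)-d(\phi K_\nu)-\phi\,dP .
\end{aligned}
\end{equation}
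Here $\nu$ acts on invariant functions as $-Y/\phi$. Let $\sigma$ be the trace-free part of $\phi(A+b)$, and set
\[
\rho=\phi^2,\quad \eta=w-d\log\phi,\quad \Theta=\frac{H+P}{\phi},\quad
\varkappa=\phi K_\nu+Y(\log\phi)+\tfrac16\rho\Theta+\dv Y .
\]
Invariant data correspond bijectively to tuples $(\gamma,\eta,\Theta,\rho,Y,\sigma,\varkappa)$, subject only to $\rho>0$ and $\tr\sigma=0$. Define
\[
E_+=\mu_G+J_G(\nu),\qquad E_-=\rho\,(\mu_G-J_G(\nu)),\qquad E_0=\phi J_G^\top .
\]
Then $\mu_G>|J_G|$ if and only if $(E_+,E_-,E_0)$ lies in the open convex cone
\begin{equation}\label{eq:cone}
E_+>0,\qquad E_+E_->|E_0|^2 .
\end{equation}

\begin{lemma}\label{lem:null}
Let $V=\frac12R_\gamma+\dv\eta-|\eta|^2$ and $D=\dv Y$, and let $\Sigma$ be the trace-free part of $L_Y\gamma$. Then
\begin{align*}
E_+&=V+\varkappa\Theta+Y(\Theta)+\tfrac16\rho\Theta^2-\frac{|\sigma|^2}{2\rho},\\
E_-&=-\Delta\rho-\dv\big(\rho(2\eta+\Theta Y)\big)+(V+\varkappa\Theta)\rho+\tfrac16\rho^2\Theta^2+e_-,\\
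E_0&=-\tfrac12\rho\,d\Theta+e_0,
\end{align*}
where the following terms do not involve $\rho$:
\begin{align*}
e_-&=-2Y(D)+2\varkappa D-\tfrac83D^2-\tfrac12|\Sigma+\sigma|^2,\\
e_0&=-L_Y\eta-D\eta-d\varkappa+\tfrac13dD+\dv(\sigma+\tfrac12\Sigma).
\end{align*}
\end{lemma}

\begin{proof}
Put $\eta_\pm=\pm w-d\log\phi$ and $\theta_\pm=H\pm P$. The first two lines of \eqref{eq:split} give
\begin{equation}\label{eq:null}
\mu_G\pm J_G(\nu)=\tfrac12R_\gamma+\dv\eta_\pm-|\eta_\pm|^2-\nu(\theta_\pm)-\tfrac12|A\pm b|^2-\tfrac12\theta_+\theta_-\pm K_\nu\theta_\pm .
\end{equation}
Write $t=\rho\Theta=\phi\theta_+$ and $B=\phi\theta_-=-2D-t$. For the upper sign, the first three terms add up to $V$, and the others to
\[
Y(\Theta)+\Theta\big(Y(\log\phi)+D+\phi K_\nu\big)+\tfrac13\rho\Theta^2-\frac{|\sigma|^2}{2\rho}.
\]
For the lower sign, multiply by $\rho$. As $\eta_-=-\eta-d\log\rho$, the first three terms give $-\Delta\rho-2\dv(\rho\eta)+V\rho$. The others give
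\[
Y(B)-B\big(\varkappa-D+\tfrac13t+\tfrac16B\big)-\tfrac12|\Sigma+\sigma|^2=-\dv(tY)+\varkappa t+\tfrac16t^2+e_- .
\]
Finally, insert $\phi H=-D$, $\phi P=t+D$ and $\phi b=\sigma+\frac12\Sigma+\frac13(t+D)\gamma$ in the last line of \eqref{eq:split}. The result is $E_0=e_0-\frac12dt+t\,d\log\phi$.
\end{proof}

Given $(g,k)$ and a function $f$, consider the product data $(g+dt^2,k)$ on $M\times\R$ and the coordinate $u=f-t$. The level sets of $u$ are the translates of the graph of $f$, and
\[
\gamma=g+df^2,\qquad Y=-\nabla^\gamma f,\qquad |df|_\gamma\le 1,\qquad \phi=(1+|df|_g^2)^{-1/2}.
\]
Equation \eqref{eq:jang} says exactly that $\Theta=\tau f$.

\begin{lemma}\label{lem:estimates}
For $(g,k)$ in a compact set of data and $\tau\in(0,1]$, equation \eqref{eq:jang} has a unique solution, which depends continuously on $(g,k)$. The following bounds hold uniformly in $(g,k)$ and $\tau$. The injectivity radius of $\gamma$ is bounded below. The curvature of $\gamma$ and the tensors $\eta,\Theta,\rho,Y,\sigma,\varkappa$ are bounded, together with all their derivatives. The volume of $\{|f-c|\le1\}$ is bounded.
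\end{lemma}

\begin{proof}
Let $f$ be a solution. By the maximum principle, $|\tau f|\le\max|\tr_gk|$. Hence $H=\phi\Theta-P$ is bounded. Thus $\nu$ is a unit vector field on $M\times\R$ with bounded divergence. The divergence theorem gives the volume bound. It also shows that a compactly supported modification of the subgraph decreases its perimeter by at most a constant times the modified volume.

In a 4-dimensional ambient space, such almost minimising boundaries are $C^{1,\alpha}$ graphs over their tangent planes in balls of a fixed radius, with uniform bounds. This is the standard compactness and regularity theory, as applied to Jang graphs by Eichmair \cite[Appendix A]{Ei}. In these balls, the equation prescribes $H$ as a uniformly smooth function of the position and the normal. Schauder estimates now bound all derivatives of $A$, and so those of $\phi,Y,b,w,K_\nu$ and $\Theta$.

Multiplied by $\phi$, the upper identity in \eqref{eq:null} takes the form
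\[
-\Delta\phi+\langle2w+\Theta Y,d\phi\rangle+c\,\phi=0,
\]
where $c$ is bounded with all its derivatives. Harnack's inequality and Schauder estimates bound all derivatives of $d\log\phi$. This proves the estimates.

For fixed $\tau$, the volume of $\gamma$ is at most $C/\tau$, and hence so is its diameter. Since $\phi=1$ at a maximum of $f$, we get $\phi\ge e^{-C/\tau}$. Thus $f$ is bounded a priori in every $C^n(M,g)$. The linearisation of \eqref{eq:jang} is invertible, and solutions are unique, by the maximum principle. Existence follows by the continuity method along $(g,rk)$, $r\in[0,1]$, starting from $f=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:umbilic}]
Choose $\delta>0$ with $\mu-|J|\ge\delta$ along the family. We deform the product data through invariant data satisfying \eqref{eq:cone}, and then apply Lemma \ref{lem:KK}. That lemma sends the product data to $(g,k)$. We omit $s$, and $C$ denotes constants independent of $s$ and $\tau$. Write $\rho_0$ for the initial value of $\rho$. Note that $|d\Theta|\le\tau$ and $Y(\Theta)\le0$.

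\emph{First step: an adjoint equation.} Consider the operator
\[
\cL v=-\Delta v+\langle2\eta+\Theta Y,dv\rangle+c_0v,\qquad c_0=V+\varkappa\Theta+\tfrac16\rho_0\Theta^2 .
\]
It is a relative of the stability operator of \cite{AMS,GS}. Lemma \ref{lem:null} gives $c_0\ge E_+\ge\delta$. Hence $\cL$ has a positivity preserving inverse, and so does $\cL^*$. Let $F\ge0$ solve $\cL^*F=1$. Evaluating at a minimum of $F$ gives $F\ge1/C$.

For an upper bound, let $v=1/\cosh(\beta(f-c))$. If $\beta>0$ is small, independently of $c$ and $\tau$, then $\cL v\ge\delta v/2$. The volume bound gives
\[
\frac\delta2\int Fv\le\int F\,\cL v=\int v\le C .
\]
So $F$ is bounded in $L^1$ on unit balls. By local elliptic estimates, $F$ and all its derivatives are uniformly bounded.

\emph{Second step: stretching.} Put $\rho=\rho_0+\lambda F$, keep the other variables fixed, and let $\lambda$ grow from $0$ to a number $\lambda_*$ chosen below. By Lemma \ref{lem:null}, $E_+$ does not decrease, $E_-$ increases by at least $\lambda\cL^*F=\lambda$, and $E_0$ changes by $-\frac12\lambda F\,d\Theta$. The initial triple minus $(\delta/2,0,0)$ lies in the cone \eqref{eq:cone}. The triple $(\delta/2,\lambda,-\frac12\lambda F\,d\Theta)$ lies in its closure if $\lambda_*F^2\tau^2\le2\delta$. So \eqref{eq:cone} is preserved when $\tau$ is small.

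\emph{Third step: removing the shift.} Now let $\lambda=\lambda_*$, and let $r$ decrease from $1$ to $0$ in
\[
(\gamma,\ \eta,\ \Theta,\ r\rho_0+\lambda F,\ rY,\ r\sigma,\ r\varkappa).
\]
From $c_0\ge\delta$ and $\cL^*F=1$ we get, with $C$ independent of $\lambda\geq1$,
\begin{align*}
E_+&\ge\delta-\tau-C|\Theta|+\lambda\Theta^2/C-C/\lambda,\\
E_-&\ge\lambda\big(1-C\tau-C|\Theta|+\lambda\Theta^2/C\big)-C,\\
|E_0|&\le C+C\lambda\tau .
\end{align*}
Moreover $-C|\Theta|+\lambda\Theta^2/C\ge-C^3/\lambda$. Fix $\lambda_*$ large, independently of $\tau$, and then take $\tau$ small. We obtain $E_+\ge\delta/2$, $E_-\ge\lambda_*/2$ and $|E_0|\le2C$, and \eqref{eq:cone} holds.

\emph{Fourth step: removing $w$.} At this point
\[
\phi^2=\lambda_*F,\quad Y=0,\quad A=0,\quad b=\tfrac13\phi\Theta\gamma,\quad K_\nu=-\tfrac16\phi\Theta,\quad \mu_G\ge\delta/4 .
\]
Scale $w$ down to zero, keeping $G$, $b$ and $K_\nu$ fixed. By \eqref{eq:split}, this increases $\mu_G$, decreases $|J_G(\nu)|$ and does not change $J_G^\top$.

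Lemma \ref{lem:KK} sends the final data to $\hat g=\phi\gamma$ and $\hat k=\frac14\phi^{1/2}\tau f\,\hat g$. The function $\phi$ is now bounded above and below, with bounded derivatives. Properties (1)--(4) follow.
\end{proof}

\section{Sphere systems and the dominant energy condition}\label{sec:spheres}

Here we prove Theorem \ref{thm:DEC}. The umbilic data $(g,hg)$ in $\cD(M)$ form the space
\[
\cU=\{(g,h):R_g+6h^2>4|dh|\}.
\]
A \emph{system} $\Sigma$ is a finite, possibly empty, collection of embedded spheres in $M$ with disjoint collars $S^2\times[-r,r]$. Its \emph{pieces} are the components of $M\setminus\Sigma$. Capping a piece $W$ with balls gives a closed manifold $\widehat W$. A \emph{labelling} $\ell$ assigns $+$, $0$ or $-$ to each piece. Let $\cU(\Sigma,\ell)$ consist of the pairs $(g,h)\in\cU$ such that:
\begin{itemize}
\item $g=g_{S^2}+dt^2$ and $h=0$ on the collars;
\item $h\ge0$, $h=0$ or $h\le0$ on each piece, according to its label.
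\end{itemize}
Shrinking the collars enlarges this space, and we shall shrink them when needed. For systems with disjoint collars,
\begin{equation}\label{eq:intersect}
\cU(\Sigma,\ell)\cap\cU(\Sigma',\ell')=\cU(\Sigma\cup\Sigma',\ell''),
\end{equation}
where $\ell''$ is the common value of $\ell$ and $\ell'$ where they agree, and is $0$ elsewhere.

\begin{lemma}\label{lem:pieces}
If $\widehat W$ has an aspherical summand for some piece $W$ labelled $0$, then $\cU(\Sigma,\ell)$ is empty. Otherwise it is non-empty and weakly contractible.
\end{lemma}

\begin{proof}
The space is a product over the pieces. For the label $0$, the factor is the space of PSC metrics on $\widehat W$ which equal a fixed torpedo metric on the added balls. By the Gromov--Lawson--Chernysh theorem \cite{EF}, its inclusion in the space of all PSC metrics on $\widehat W$ is a weak equivalence. The latter space is empty if $\widehat W$ has an aspherical summand, and is contractible otherwise \cite{BK}.

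Consider the label $+$; the label $-$ is symmetric. Let $W_0$ be the piece with the open collars removed. Attach half-cylinders to it, and extend the data by $(g_{S^2}+dt^2,0)$. Pull back a given compact family by the flow, up to time $5$, of a vector field equal to $\partial_t$ on the half-cylinders. This homotopy inserts a standard cylinder of length $5$ at each boundary sphere.

Let $\beta$ be equal to $1$ on the old part, and decrease to $0$ along the inserted cylinders, with $|\beta'|\le\frac14$. For $B\ge0$ put $h_B=\tan(\beta\arctan B)$. Then $4|dh_B|\le\frac\pi2(1+h_B^2)<2+6h_B^2$. On the old part $h\ge0$ and $h_B=B$. So adding $h_B$ to $h$ keeps us in $\cU$ for all $B$.

Finally, let $g_*$ be any metric which is standard on the cylinders. If $B$ is large, the segment from $(g,h+h_B)$ to $(g_*,h_B)$ lies in $\cU$. This contracts the family, and $(g_*,h_B)$ shows that the factor is non-empty.
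\end{proof}

We next record where the aspherical summands are. Orient $M$ and let $\pi=\pi_1(M)$. The group $H_3(\pi;\mathbb Q)$ has basis $[N_1],\dots,[N_a]$. For a piece $W$, the classifying map $W\to B\pi$ extends over $\widehat W$, uniquely up to homotopy. This defines a class $[W]\in H_3(\pi;\mathbb Q)$, which is additive when spheres are added to the system.

\begin{lemma}\label{lem:summands}
There is a partition of $\{1,\dots,a\}$ into sets $I(W)$ with $[W]=\sum_{i\in I(W)}[N_i]$. The set $I(W)$ is empty if and only if $\widehat W$ has no aspherical summand.
\end{lemma}

\begin{proof}
By additivity we may add spheres until all capped pieces are irreducible. By uniqueness of the prime decomposition, exactly $a$ of them are aspherical. The others have finite fundamental group and class zero. The fundamental group of an aspherical piece is an infinite, non-cyclic, freely indecomposable free factor of $\pi$. By the Kurosh theorem it is conjugate to some $\pi_1(N_i)$, so the class of the piece is $\pm[N_i]$. These $a$ classes add up to $[N_1]+\dots+[N_a]$, and the claim follows.
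\end{proof}

Let $\zeta\in\{+,-\}^a$. Call $\Sigma$ \emph{$\zeta$-admissible} if $\zeta$ is constant on each $I(W)$. In that case label $W$ by this constant, or by $0$ if $I(W)=\emptyset$, and write $\cU_\zeta(\Sigma)$ for the resulting space. For disjoint $\zeta$-admissible systems, $\bigcap_v\cU_\zeta(\Sigma_v)$ contains $\cU_\zeta(\bigcup_v\Sigma_v)$. So it is non-empty, and hence weakly contractible by \eqref{eq:intersect} and Lemma \ref{lem:pieces}.

Fix a system $\Sigma_*$ of $a$ spheres cutting off punctured copies $N_i^\circ$ of the $N_i$. It is admissible for every $\zeta$. We choose \emph{models} $x_\zeta\in\cU_\zeta(\Sigma_*)$ as follows. Fix a smooth function $\psi\le0$ on $[0,1)$, equal to $0$ near $0$ and to $\log(1-t)$ near $1$. Then $\psi''/(1+\psi'^2)\ge-c_*$ for some $c_*>0$. We require that $N_i^\circ$ contain a smaller compact copy $N_i'$ with a standard cylinder $S^2\times[0,1]$ attached along $t=0$. We also require that $h=\zeta_iB$ on both, for a constant $B>c_*$. The proof of Lemma \ref{lem:pieces} provides such data.

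\begin{lemma}\label{lem:barrier}
If a data set agrees with $x_\zeta$ on $N_i^\circ$, then the solution of \eqref{eq:jang} satisfies $\zeta_if\ge B/\tau$ on $N_i'$.
\end{lemma}

\begin{proof}
By the symmetry $(k,f)\mapsto(-k,-f)$, assume $\zeta_i=+$. Extend $\psi$ by zero to $N_i'$. Then $f-\psi$ has an interior minimum on $N_i'\cup(S^2\times[0,1))$. At that point \eqref{eq:jang} gives $\tau f\ge2B-c_*>B$. Hence $f-\psi\ge B/\tau$ throughout.
\end{proof}

We shall use the standard \emph{carrier lemma}. Let a finite complex $S$ be covered by subcomplexes $B_v$. Let $\cU_v\subset\cU$ be such that $\bigcap_{v\in\sigma}\cU_v$ is non-empty and weakly contractible whenever $\bigcap_{v\in\sigma}B_v\ne\emptyset$. Then there is a map $S\to\cU$ sending each $B_v$ into $\cU_v$, and any two such maps are homotopic. Indeed, maps and homotopies extend cell by cell, a cell $e$ being sent into $\bigcap_{B_v\supset e}\cU_v$.

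\begin{proposition}\label{prop:contract}
Let $S$ be a connected finite simplicial complex and let $x:S\to\cD(M)$ be continuous. There is $L>0$ such that, for every sufficiently small $\tau$, some $\zeta$ has the following properties.
\begin{enumerate}
\item The map $x$ is homotopic to the constant map $x_\zeta$.
\item If $\pm f_s\ge L$ on $N_i'$ for some $s\in S$, then $\zeta_i=\pm$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $d=\dim S$, and replace $x$ by the family of Proposition \ref{prop:umbilic}. We shall choose $\alpha$ large, then $l$ large, both depending only on $C$ and $d$. We put $L=(2d+4)l$ and finally take $\tau$ small.

\emph{First step: a wide PSC band.} On $\{|f_s|\le L+1\}$ we have $|h_s|+|dh_s|=O(\tau)$, and so $R\ge1/(2C)$. We may therefore cut off $h_s$, by a linear homotopy in $\cU$, so that it vanishes on $\{|f_s|\le L\}$. We still have $f_sh_s\ge0$.

Fix an even function $\omega\in C_c^\infty((-2d-4,2d+4))$. We ask that it be $0$ within distance $\frac14$ of the odd integers, and $-1$ within distance $\frac14$ of $2,4,\dots,2d+2$. The first two derivatives of $\alpha\omega(f_s/l)$ are $O(\alpha/l)$. So, for $l$ large, the metrics $e^{2r\alpha\omega(f_s/l)}\hat g_s$, $r\in[0,1]$, have PSC on $\{|f_s|\le L\}$, and they do not change elsewhere. Write $g_s$ for the final metric.

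\emph{Second step: minimal spheres.} Fix $s$, a sign $\pm$ and $j\in\{0,\dots,d\}$. Fix a small radius $r_0=r_0(C)$. Let $O$ and $O'$ be the closed $r_0$-neighborhoods, for $\hat g_s$, of
\[
\{\pm f_s\ge(2j+3)l\}\quad\text{and}\quad\{\pm f_s\le(2j+1)l\}.
\]
Let $E^\pm$ minimise the $g_s$-perimeter among sets which contain $O$ and are disjoint from $O'$. By the coarea formula, some regular level of $\pm f_s$ in $[(2j+2)l,(2j+2)l+1]$ has bounded $\hat g_s$-area. So the minimum is at most $C'e^{-2\alpha}$, where $C'=C'(C)$.

Suppose that a point $y\in O$ lies in the support of the perimeter measure. On $B_{r_0}(y)$ we have $g_s=\hat g_s$, and this ball misses $O'$. The volume $v(r)$ of $B_r(y)\setminus E^\pm$ is positive. Comparison with $E^\pm\cup B_r(y)$ and the isoperimetric inequality give $v^{2/3}\le C'v'$, so $v(r_0)$ has a uniform lower bound. So does the volume of $E^\pm\cap B_{r_0}(y)$, because $y$ lies in a closed $r_0$-ball contained in $O$. The relative isoperimetric inequality now bounds the perimeter from below in terms of $C$. This is impossible for large $\alpha$. The same argument applies to $O'$.

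Thus $\partial E^\pm$ avoids the obstacles. It is a smooth, closed, two-sided, stable minimal surface, possibly empty. It lies in the PSC region of an orientable manifold, so it is a union of spheres. Let $\Sigma=\partial E^+\cup\partial E^-$. It lies in the \emph{window}
\[
\{(2j+1)l<|f_s|<(2j+3)l\}.
\]
Label the pieces contained in $E^\pm$ by $\pm$, and the others by $0$. Then $\pm f_s>0$ on the closure of $E^\pm$, and $|f_s|<L$ on the closures of the other pieces.

By Lemma \ref{lem:neck}, there is a path $g_s+\beta_r$, $r\in[0,1]$, with $\beta_0=0$, which preserves PSC and produces standard collars along $\Sigma$. It is compactly supported in the window. Let $\chi$ be a cutoff function supported in the window, equal to $1$ on the collars and on the supports of the $\beta_r$. For $s'$ in a neighborhood $U_s$ of $s$, the path
\begin{equation}\label{eq:local}
g_{s'}+\beta_r+r\chi(g_s-g_{s'})
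\end{equation}
has the same properties, and the above strict inequalities hold for $f_{s'}$. Its endpoint, paired with $h_{s'}$, lies in $\cU(\Sigma,\ell)$. We choose $U_s$ so that this holds for all $j$.

\emph{Third step: patching.} Pass to a fine barycentric subdivision of $S$, so that the closed star of each vertex $v$ lies in some $U_{s(v)}$. Let $j(v)$ be the dimension of the simplex whose barycentre is $v$. Adjacent vertices have different values of $j$. Let $(\Sigma_v,\ell_v)$ be the labelled system given by $s(v)$ and $j(v)$.

Let $t_v$ be the barycentric coordinates. For each $v$, run the deformation \eqref{eq:local} up to time $\min\{1,(d+1)t_v\}$. At a given parameter, the active deformations take place in disjoint windows. The sets $B_v=\{t_v=\max_wt_w\}$ cover $S$, and are subcomplexes of a subdivision. We have obtained a homotopic map which sends $B_v$ into $\cU(\Sigma_v,\ell_v)$.

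Call $v\ne w$ \emph{neighbors} if $B_v\cap B_w\neq\emptyset$. Their systems are disjoint. By Lemmas \ref{lem:pieces} and \ref{lem:summands}, the piece $W$ of $\Sigma_v$ with $i\in I(W)$ has a non-zero label. The same reasoning, applied to \eqref{eq:intersect}, shows that neighbors give the same label. Since $S$ is connected, this label $\zeta_i$ does not depend on $v$. Every $\Sigma_v$ is $\zeta$-admissible.

If $\pm f_s\ge L$ on $N_i'$ and $s\in B_v$, then $N'_i$ lies in a piece $W$ of $\Sigma_v$ labelled $\pm$. By additivity, $i\in I(W)$. This proves (2).

\emph{Fourth step: surgery.} Consider any assignment $v\mapsto\Sigma_v$ of $\zeta$-admissible systems which are disjoint for neighbors. By the carrier lemma, it determines a homotopy class, that of the maps sending $B_v$ into $\cU_\zeta(\Sigma_v)$. For our assignment this is the class of $x$, because $\cU_\zeta(\Sigma_v)\subset\cU(\Sigma_v,\ell_v)$.

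The class does not change if we replace one $\Sigma_v$ by an admissible $\Sigma_v'$ disjoint from $\Sigma_v$ and from the systems of the neighbors. To see this, apply the carrier lemma with $B_v$ listed twice. We now use Hatcher's surgery argument \cite{Hat}; see also \cite{BBS}.

Passing to nearly parallel copies, make all $\Sigma_v$ transverse to $\Sigma_*$. Consider all discs in $\Sigma_*$ bounded by a circle of some $\Sigma_v\cap\Sigma_*$. Choose one, $\Delta$, which is minimal under inclusion, say with $\partial\Delta\subset\Sigma_v$. By minimality, the interior of $\Delta$ misses $\Sigma_v$, and $\Delta$ misses the systems of all neighbors of $v$. Push $\Sigma_v$ slightly off itself, moving the sphere through $\partial\Delta$ towards $\Delta$. Then perform surgery along $\Delta$, and keep both resulting spheres.

The new system is disjoint from $\Sigma_v$ and from the systems of its neighbors. It is admissible, because the two new spheres and the old one bound a three-holed 3-sphere, whose class is zero. It meets $\Sigma_*$ in one circle fewer. After finitely many steps, all $\Sigma_v$ miss $\Sigma_*$.

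Now add $S$ itself to the cover, with the space $\cU_\zeta(\Sigma_*)$. The carrier lemma gives a representative of our class with values in this weakly contractible space. This proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:DEC}]
Take for $S$ a point or a sphere of positive dimension. We find that every component contains a model and is weakly contractible, hence contractible. Given a path from $x_{\zeta'}$ to $x_{\zeta''}$, apply Proposition \ref{prop:contract} to it with $\tau\le B/L$. Property (2) and Lemma \ref{lem:barrier} give $\zeta'=\zeta=\zeta''$.
\end{proof}

\begin{remark}\label{rem:recognise}
Suppose that $x\in\cD(M)$ agrees with a constant rescaling of $x_\zeta$ on $\bigcup_iN_i^\circ$. After rescaling back, the same argument shows that $x$ lies in the component of $x_\zeta$.
\end{remark}

\section{Replacing matter by gravitational waves}\label{sec:waves}

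We prove Theorem \ref{thm:waves}. The same proof gives its analogue for asymptotically flat data, with $\Lambda=0$ and $S$ compact. In that case $T_s$ and $T'_s$ are assumed continuous in every $W^{n,p}_{-q-2}$, and we omit the assertion about $D\Phi^*$. We treat both cases together and write $X$ for $M$ or $M_\infty$. If $X=M$, weights are to be ignored.

Put $\EE=W^{2,p}_{-q}$ and $\FF=L^p_{-q-2}$, and write $\|\cdot\|$ for their norms. Fix $q'\in(q/2,q)$. The embedding $\EE\subset C^1_{-q'}$ is compact. In this section, constants may depend on $s$ but are locally bounded. A quantity is $o(1)$ if it tends to zero as $(s,\lambda)\to(s_0,\infty)$ for every $s_0$, where $\lambda$ is the frequency. We mostly omit $s$.

\emph{First step: an elliptic correction.} Let $\mathring\nabla$ be the connection of a fixed metric, which is $\mathring g$ if $X=M_\infty$. Let $z=(v,\varpi)$ consist of a function and a 1-form. Following the pattern of \cite{CS}, set
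\[
x^z=(e^{4v}g,e^{2v}k^\varpi),\qquad k^\varpi=k+\mathsf S-\tfrac14(\tr_g\mathsf S)g,\qquad \mathsf S_{ij}=\mathring\nabla_i\varpi_j+\mathring\nabla_j\varpi_i .
\]
Write $T'=(m',j')$. By \eqref{eq:conf}, $\Phi(x^z)=T'$ is equivalent to the vanishing of
\[
\cF(x,z)=\begin{pmatrix}\mu(g,k^\varpi)-4\Delta v-4|dv|^2-e^{4v}(\Lambda+m')\\ J(g,k^\varpi)+4k^\varpi(\nabla v,\cdot)-e^{2v}j'\end{pmatrix}.
\]
We expand $\cF(x,z)=\Phi(x)-T'+P_xz+\cN_x(z)$.

The linear operator $P_x$ has principal part $g^{ij}\mathring\nabla_i\mathring\nabla_j(-4v,\varpi)$, and is Fredholm from $\EE$ to $\FF$ (see \cite{Ba} for $M_\infty$). Its other coefficients are affine in $(\mathring\nabla g,k)$ and smooth in $g$. The remainder $\cN_x$ is at least quadratic in $(z,\mathring\nabla z)$, and depends on $x$ only through the undifferentiated metric. Since $2q'>q$, for $z$ small in $C^1_{-q'}$ we have
\begin{equation}\label{eq:quad}
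\|\cN_x(z)\|\le C_1|z|_{C^1_{-q'}}^2,\qquad \|D\cN_x(z)z'\|\le C_1|z|_{C^1_{-q'}}|z'|_{C^1_{-q'}} .
\end{equation}

\emph{Second step: an inverse modulo smooth terms.} We claim that there are operators $Q:\FF\to\EE$ and $\Pi:\FF\to C_c^\infty$, norm continuous in $s$, such that
\[
P_xQF=F+\Pi F .
\]
Moreover, locally in $s$, we can write $\Pi F=\sum_i\langle F,\ell_i\rangle\theta_i$. Here the sum is finite, the $\theta_i\in C_c^\infty$ are fixed, and the $\ell_i$ are continuous in $s$ with values in $C^\infty_{loc}$.

Indeed, at $s_0$ choose a complement $V_0\subset C_c^\infty$ of the image of $P_x$. Choose also a complement $\EE_0$ of its kernel, defined as the annihilator of finitely many smooth compactly supported sections. For $s$ near $s_0$, the map $(z,\theta)\mapsto P_xz-\theta$ is an isomorphism $\EE_0\times V_0\to\FF$. Let $(Q,\Pi)$ be its inverse. Each $P_x^*\ell_i$ annihilates $\EE_0$, so it is smooth, and elliptic regularity applies to $\ell_i$. A partition of unity on $S$ proves the claim.

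We define a weaker norm on $\FF$ by
\[
|F|_w=|QF|_{C^1_{-q'}}+|\Pi F|_{C^0}.
\]
By compactness, weak convergence in $\FF$ implies convergence in this norm.

\emph{Third step: the waves.} Write $T=(m,j)$. At a point of $S\times X$, choose coordinates $u^1,u^2,u^3$ which are orthonormal there, with $j$ parallel to $du^1$. There are constants $c_i>0$ with sum $1$ such that, near this point,
\begin{equation}\label{eq:dust}
j=\sum_ij_i\,du^i,\qquad c_im>|j_i||du^i|,\qquad \tfrac12<|du^i|<2 .
\end{equation}
Take a countable, locally finite family of cutoff functions subordinate to such neighborhoods, whose squares add up to $1$. For $\theta$ in the range of $\Pi$ with $|\theta|_{C^0}\le\eta$, the inequalities \eqref{eq:dust} persist for $T+\theta$. Here $\eta=\eta(s)>0$ is small and continuous. After relabelling, we have
\[
T+\theta=\sum_n\chi_n^2\,(m_n,\ j_n\,du_n),\qquad m_n>|j_n||du_n|,
\]
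where $m_n,j_n$ are affine in $\theta$ and the functions $u_n$ are fixed. Multiply $u_n$ by $10^n$ and divide $j_n$ accordingly. Then $d(u_n\pm u_{n'})\ne0$ on overlaps, for $n\ne n'$.

Let $\chi$ be a compactly supported cutoff function, equal to $1$ on the supports of all $\theta_i$. If $X=M$, take $\chi\equiv1$. Choose symmetric tensors $e_n$ near the support of $\chi_n$ with $|e_n|=1$, $\tr e_n=0$ and $e_n(\nabla u_n,\cdot)=0$. Define $\alpha_n,\beta_n$ by $\alpha_n\pm\beta_n=\chi\chi_n\sqrt{m_n\pm j_n|du_n|}$, and put
\[
w=w(\theta)=\sum_n\Big(\frac{4\alpha_n}{\lambda|du_n|}\sin(\lambda u_n)\,e_n,\ \ 2\beta_n\cos(\lambda u_n)\,e_n\Big).
\]

Call a term \emph{oscillatory} if it is a finite sum of terms $be^{i\lambda\psi}$ of the following kind. The phase $\psi$ is one of $\pm u_n$, $\pm2u_n$, or $\pm u_n\pm u_{n'}$ with $n\neq n'$. The amplitude $b$ is supported in a fixed compact set on which $d\psi\neq0$, and its derivatives are bounded for $\lambda\ge1$. Oscillatory terms are bounded in $\FF$ and are $o(1)$ in $|\cdot|_w$. By integration by parts, their pairing with a smooth section is $O(\lambda^{-N})$ for every $N$.

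The term $D\Phi_x(w)$ is oscillatory. Indeed, its terms of order $\lambda$ vanish because $e_n$ is trace-free and transverse. For a single wave $(\dot g,\dot k)$, the quadratic part of $\Phi$ equals
\[
\Big(\tfrac12\langle\dot g,\Delta\dot g\rangle+\tfrac38|\nabla\dot g|^2-\tfrac12|\dot k|^2,\ \ d\langle\dot g,\dot k\rangle-\tfrac12\langle\nabla\dot g,\dot k\rangle\Big)+O(\lambda^{-1}).
\]
Its mean over the phase is
\[
-\big(\alpha_n^2+\beta_n^2,\ 2\alpha_n\beta_n\,du_n/|du_n|\big)=-\chi^2\chi_n^2\,(m_n,j_n\,du_n).
\]
Products of two different waves are oscillatory. Terms of higher degree are $O(\lambda^{-1})$, since they contain a further undifferentiated factor $\dot g$. Therefore
\begin{equation}\label{eq:expand}
\begin{aligned}
\Phi(x+\e w)-T'&=\e\,D\Phi_x(w)+\e^2\big((1-\chi^2)T-\theta+r\big),\\
P_{x+\e w}&=P_x+\e P' .
\end{aligned}
\end{equation}
Here $r$ and the lower order coefficients of $P'$ are oscillatory up to $O(\lambda^{-1})$. The second order coefficients of $P'$ are $O(\lambda^{-1})$. All of these have compact support, and the same statements hold for their derivatives in $\theta$.

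\emph{Fourth step: the frequency.} Put $z_1=-QD\Phi_x(w)$ and $\theta'=-\Pi D\Phi_x(w)$. Then $z_1$ and $\partial_\theta z_1$ are bounded in $\EE$ and are $o(1)$ in $C^1_{-q'}$. Since the $\ell_i$ are smooth, there are positive continuous functions $K_N$ on $S$ with
\[
\|\theta'\|+\|\partial_\theta\theta'\|\le K_N\lambda^{-N},\qquad N=1,2,\dots
\]
On $\{\e>0\}$ define
\[
\lambda_1=\min_{N\ge1}\big((K_N/\e^2)^{1/N}+N\big).
\]
This function is continuous, since locally only finitely many $N$ compete. For $\lambda\ge\lambda_1$, the left side of the previous estimate is at most $\min\{\e^2,K_2\lambda^{-2}\}\le\e K_2^{1/2}/\lambda$. So $\theta'/\e$ and its derivative in $\theta$ are $o(1)$. On the other hand, taking $N>2n$ shows that
\begin{equation}\label{eq:slow}
\e\lambda_1^n\to0\quad\text{as }s\to s_0,\quad\text{for all }n\text{ and all }s_0\text{ with }\e(s_0)=0 .
\end{equation}

\emph{Fifth step: the fixed point.} Let $\e>0$ and $\lambda\geq\lambda_1$. For $F\in\FF$ set $\theta=\Pi F$ and $z=\e z_1+\e^2QF$. In this way the cokernel of $P_x$ is absorbed by the amplitudes of the waves. By \eqref{eq:expand}, we have $\cF(x+\e w,z)=\e^2(F+\cG(F))$, where
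\[
\cG(F)=(1-\chi^2)T+r+\e^{-1}\theta'+P'z_1+\e P'QF+\e^{-2}\cN_{x+\e w}(z).
\]
The structure of $P'$ and the compactness of $\EE\subset C^1_{-q'}$ give
\[
\|P'z_1\|=o(1),\qquad\|P'QF\|\le C|F|_w+o(1)\|F\|,\qquad |P'QF|_w\le o(1)\|F\|,
\]
and likewise for the derivatives in $\theta$. Together with \eqref{eq:quad}, this yields the following estimates on the closed convex set $\mathcal B=\{\|F\|\le C_0,\ |F|_w\le\eta\}$:
\begin{align*}
\|\cG(F)\|&\le C+o(1),&|\cG(F)|_w&\le|(1-\chi^2)T|_w+C_2\eta^2+o(1),\\
\|D\cG(F)F'\|&\le C|F'|_w+o(1)\|F'\|,&|D\cG(F)F'|_w&\le C_2\eta|F'|_w+o(1)\|F'\| .
\end{align*}
The constant $C_2$ comes only from \eqref{eq:quad} and from the norms of $Q$ and $\Pi$. It is independent of $\eta$, $\chi$ and $C_0$. The constant $C$ is independent of $C_0$. We may take both continuous in $s$.

Choose first $\eta$ with $C_2\eta\le\frac14$, then $\chi$ with $|(1-\chi^2)T|_w\le\eta/4$, and then $C_0=2C$. By paracompactness there is a continuous function $\lambda_0$ on $S$ with the following property. For $\lambda=\lambda_0+\lambda_1$, the map $-\cG$ sends $\mathcal B$ into its interior, and is a contraction for the norm $|\cdot|_w+(4C)^{-1}\|\cdot\|$. Its fixed point is continuous in $s$ on $\{\e>0\}$. Set $y_s=(x+\e w)^z$ there. Where $\e=0$, set $\e w=0$ and $z=0$, so that $y_s=x_s$. Then $\Phi(y_s)=T'_s$ for all $s$.

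\emph{Sixth step: conclusion.} By \eqref{eq:slow}, $x+\e w$ is continuous on all of $S$ in the smooth topology. Since $\|z\|=O(\e)$, the correction $z$ is continuous in $\EE$. It solves the semilinear elliptic system $\cF(x+\e w,z)=0$, and $p>3$. By elliptic regularity, it is continuous in every $W^{n,p}_{-q}$. The metric changes by $O(\eta)+o(1)$ in $C^0$.

Finally, let $X=M$ and $\e>0$. The operator $\mathrm{id}+D\cG$ is invertible. Up to the factors $e^{4v}$, $e^{2v}$ and $\e^2$, it is the composition of $D\Phi_{y_s}$ with a bounded map into $W^{2,p}\times W^{1,p}$. So $D\Phi_{y_s}$ is onto $L^p$, and its adjoint is injective. \qed

\section{Applications to asymptotically flat initial data sets}\label{sec:AF}

Let $\cD^{AF}$ and $\overline\cD{}^{AF}$ be the spaces of asymptotically flat data on $M_\infty$ with $\mu>|J|$ and $\mu\ge|J|$, respectively. Let $r$ be a positive function equal to the Euclidean radius near infinity. Fix $q_1\in(q,1)$, so that $q_1<2q$. Call $u>0$ a \emph{good factor} for $(g,k)$ if
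\[
\mu u-4\Delta u>|uJ+4k(\nabla u,\cdot)| .
\]
By \eqref{eq:conf}, this says that $(u^4g,u^2k)$ satisfies the strict dominant energy condition. Good factors form a convex cone.

We first pass from the weak inequality to the strict one; compare \cite{Ja}. Given a compact family in $\overline\cD{}^{AF}$, let $\psi>0$ be the decaying solution of $-\Delta\psi=r^{-2-q_1}$. Choose $B$ with $4Br^{-2-q_1}>|k|^2$, and put $v=1-e^{-B\psi}$. Then
\begin{equation}\label{eq:strict}
-\Delta v=Be^{-B\psi}\big(r^{-2-q_1}+B|d\psi|^2\big)>|k||dv| .
\end{equation}
So $1+\e^2v$ is a good factor for every $\e>0$. Hence $\cD^{AF}\subset\overline\cD{}^{AF}$ is a weak homotopy equivalence. If the data are vacuum, then by \eqref{eq:conf} the deformed data have $\Phi=\e^2T$, with $T$ continuous and timelike up to $\e=0$.

\begin{proposition}\label{prop:AF}
The space $\cD^{AF}$ has exactly $2^a$ path components. Each is weakly contractible, and contains data for which $J$ has compact support.
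\end{proposition}

\begin{proof}
Let $\cD_o\subset\cD(M)$ consist of the data with $g(o)=|d\xi|^2$. It is a deformation retract of $\cD(M)$. Indeed, we may pull back by the flow of a cutoff of the linear vector field $-\frac12(\log g(o))\xi$. We may assume that $o$ lies outside the $N_i^\circ$ and the collars, and that the models lie in $\cD_o$.

\emph{Blowing up.} For a compact family in $\cD_o$, let
\[
u=A+\chi\cdot\big(|\xi|^{-1}-B\log|\xi|\big),
\]
where $\chi$ is a cutoff function equal to $1$ near $o$. We have $\Delta|\xi|^{-1}=O(|\xi|^{-2})$ and $\Delta\log|\xi|=|\xi|^{-2}+O(|\xi|^{-1})$. So, for $B$ large, $-\Delta u\ge|k||du|$ near $o$. For $A$ large, $u$ is then a good factor on all of $M_\infty$. At infinity, $u^4g-\mathring g=O(r^{-1}\log r)$ and $u^2k=O(r^{-2})$, with the corresponding bounds on derivatives. We obtain a family in $\cD^{AF}$. By convexity, its homotopy class does not depend on the choices.

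\emph{Compactifying.} This step is in the spirit of Lohkamp \cite{Lo}. Let $x_s$ be a compact family in $\cD^{AF}$. Let $R$ be large and put $\varrho=r/R$. Cut $x_s$ off, at scale $R$, to data $\tilde x_s$ which equal $x_s$ for $\varrho\le2$ and $(\mathring g,0)$ for $\varrho\ge3$. Along the segment from $x_s$ to $\tilde x_s$,
\begin{equation}\label{eq:error}
\mu-|J|\ge-CR^{-2-q}\varrho^{-2-2q}\qquad\text{for }\varrho\ge2 .
\end{equation}
For $\varrho\le3$ this follows from the decay of the data. For $\varrho\ge3$ it holds because $\Phi$ is linear up to terms of order $r^{-2-2q}$.

Choose smooth functions $n_1,n_2$ which vanish on $[0,1]$, with $n_i'>0$ on $(1,\infty)$ and $n_i\le Cn_i'$ on $[1,3]$. For large $t$, let $n_1=t^{1-q_1}$ and $n_2=t^3(1+t^2)^{-3/2}$. Put $U_i=\int_\varrho^\infty n_i(t)t^{-2}dt$. Its Euclidean Laplacian is $-r^{-2}n_i'(\varrho)$. Wherever $n_i\le C\varrho n_i'$, this quantity controls $|\nabla^2U_i|+r^{-1}|dU_i|$. There, for large $R$, we get
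\[
-4\Delta U_i-4|k||dU_i|\ge2r^{-2}n_i'(\varrho)
\]
along the segment. This holds everywhere for $U_1$, and for $\varrho\le3$ for $U_2$. In view of \eqref{eq:error}:
\begin{itemize}
\item $1+tU_1$ is a good factor for $x_s$, for all $t\in[0,1]$;
\item $1+U_1$ is a good factor along the whole segment;
\item $U=U_2/R$ is a good factor for $\tilde x_s$.
\end{itemize}
Near infinity, $U=(R^2+r^2)^{-1/2}$. So the factor $U$ turns $\tilde x_s$ into a family $\bar x_s$ in $\cD_o$. The blow-up of $\bar x_s$ is $\tilde x_s$ with the good factor $uU$. Interpolating linearly between $uU$ and $1+U_1$, we see that $x_s$ is homotopic in $\cD^{AF}$ to this blow-up.

By Theorem \ref{thm:DEC}, every path component is thus weakly contractible and contains the blow-up of a model. For these blow-ups, $k=0$ near infinity. Finally, a path between the blow-ups of $x_\zeta$ and $x_{\zeta'}$ compactifies to a path in $\cD(M)$. Its endpoints agree with constant rescalings of the two models on $\bigcup_i N_i^\circ$. Remark \ref{rem:recognise} gives $\zeta=\zeta'$.
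\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AF}]
Consider a map $S^d\to\cV^{AF}$. If $d=0$, assume that its two values lie in the same path component of $\overline\cD{}^{AF}$. Extend the map over a collar in the disc $D^{d+1}$ by the factors $1+\e^2v$ of \eqref{eq:strict}. By Proposition \ref{prop:AF}, it then extends over the rest of the disc, with values in $\cD^{AF}$. Section \ref{sec:waves} turns this into an extension with values in $\cV^{AF}$.

Next let $x\in\cD^{AF}$ have compactly supported $J$. Then $\Phi(x)$ is timelike for all metrics which are $C^0$-close to that of $x$. Section \ref{sec:waves} gives a path $y_t$ starting at $x$ with $\Phi(y_t)=(1-t^2)\Phi(x)$. It lies in $\overline\cD{}^{AF}$ and ends in $\cV^{AF}$. Hence $\cV^{AF}$ has $2^a$ path components, all weakly contractible.

It remains to check that $\cV^{AF}$ is an ANR. As in \cite{CL}, we construct retractions. At $x\in\cV^{AF}$, the map $D\Phi_x:W^{2,p}_{-q}\times W^{1,p}_{-q-1}\to\FF$ is surjective \cite[Section 3]{CS}. So there is a finite-dimensional space $V_1$ of smooth compactly supported variations which $D\Phi_x$ maps isomorphically onto a complement of the image of $P_x$. Let $\EE_0$ be a closed complement of $\ker P_x$. For $x'$ near $x$, the implicit function theorem gives a unique small $(b,z)\in V_1\times\EE_0$ with $\Phi((x'+b)^z)=0$.

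By elliptic regularity, $x'\mapsto(x'+b)^z$ is continuous in the smooth topology. It fixes vacuum data. Thus $x$ has a neighborhood in $\cV^{AF}$ which is a retract of an open subset of a Fr\'echet space. A separable metrisable space which is locally an ANR is an ANR \cite{Han}.
\end{proof}

\appendix

\section{Stationary data}

We prove Theorem \ref{thm:improve}. The link between causal Killing fields and the failure to improve the dominant energy condition is studied in \cite{HuL}. For a spinorial counterpart, see \cite{AG}.

If $D\Phi_x(z)$ is timelike, it pairs positively with every non-zero $(N,Z)$ with $N\ge|Z|$. So $x$ is not stationary. Conversely, suppose that the image of $D\Phi_x$ misses the open cone of timelike pairs in $C^0$. The Hahn--Banach theorem gives a non-zero measure $(N,Z)$ with $N\ge|Z|$ and $D\Phi_x^*(N,Z)=0$. This system is overdetermined elliptic, so $(N,Z)$ is smooth, and $x$ is stationary.

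By scaling, $D\Phi_x(2g,k)=(-2\Lambda,0)$. So a stationary solution has $\Lambda=0$. Let $\xi$ be the corresponding Killing field of its Ricci-flat development. We identify vectors with 1-forms. At a zero of $\xi$ on $M$, the inequality $N\ge|Z|$ forces $dN=0$ and $\nabla Z=0$. By antisymmetry $\nabla\xi=0$ there, and so $\xi\equiv0$, which is excluded. Hence $\xi$ is transverse to $M$, and we work in the region swept out by its flow.

\emph{The length of $\xi$ is constant.} It is classical that $F=d\xi$ and $*F$ are closed in vacuum. Both are invariant under $\xi$, so $i_\xi F$ and $i_\xi{*F}$ are closed. Moreover $F$ and $i_\xi F=-d\langle\xi,\xi\rangle$ are exact. Let $E$ and $B$ be the electric and magnetic parts of $F$. Stokes' theorem gives
\[
0=\int_M\big(i_\xi{*F}\wedge F-i_\xi F\wedge*F\big)=\pm\int_M\big(N(|E|^2+|B|^2)\pm2\langle Z,E\times B\rangle\big),
\]
where the signs depend on conventions. The last integrand is non-negative, so it vanishes. Thus $F=0$ where $\xi$ is timelike, while $i_\xi F=0$ and $\xi\wedge F=0$ where $\xi$ is null. In particular, $\langle\xi,\xi\rangle$ is constant.

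If $\xi$ is timelike, it is parallel. The quotient metric on $M$ is then Ricci-flat, hence flat.

\emph{A null $\xi$ is parallel too.} Choose a $\xi$-invariant null field $L$ with $\langle L,\xi\rangle=1$. Then $\nabla\xi=\xi\otimes\alpha-\alpha\otimes\xi$ for an invariant section $\alpha$ of the plane bundle $\mathcal P=\{\xi,L\}^\perp$. The equation $d{*F}=0$ becomes $\dv\alpha=0$. Since $\langle\nabla_L\alpha,\xi\rangle=\langle\nabla_\xi\alpha,L\rangle=-|\alpha|^2$, we get $\tr_{\mathcal P}\nabla\alpha=2|\alpha|^2$.

For $v,v'\in\mathcal P$, the formula for the second derivatives of a Killing field gives
\[
\langle\nabla_v\alpha,v'\rangle-\langle\alpha,v\rangle\langle\alpha,v'\rangle=\pm\Rm(L,v',v,\xi).
\]
The symmetric part of the right side is pure trace, because $\Ric(v,v')=0$ and $\mathcal P$ has rank two. Therefore $\langle\nabla_\alpha\alpha,\alpha\rangle=\frac32|\alpha|^4$. The invariant function $|\alpha|^2$ attains its maximum, and there the left side vanishes. So $\alpha=0$.

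\emph{Conclusion.} The restriction of $\xi$ to $M$ is a closed 1-form without zeros. Its kernel is isomorphic to $\xi^\perp/\xi$, which inherits a metric connection. Let $e_1,e_2$ be an orthonormal frame of $\mathcal P$. The identities $\Rm(\xi,\cdot,\cdot,\cdot)=0$ and $\Ric(e_1,e_1)=\Ric(L,e_i)=0$ give $\Rm(\cdot,\cdot,e_1,e_2)=0$. So this connection is flat, and the kernel has zero real Euler class. By Tischler's theorem \cite{Ti}, $M$ fibres over the circle, with fibres whose tangent planes are close to the kernel. The fibres are orientable and have zero Euler characteristic, so they are tori. \qed

\section{Opening a neck along a stable minimal sphere}

The next lemma is an isotopy version of the collar constructions in \cite{MS,BLM}.

\begin{lemma}\label{lem:neck}
Let $\Sigma$ be a two-sided stable minimal sphere in a 3-manifold with a PSC metric $g$. There is a path of PSC metrics, starting at $g$ and constant outside any given neighborhood of $\Sigma$, whose final metric is $g_{S^2}+dt^2$ on some collar of $\Sigma$.
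\end{lemma}

\begin{proof}
For a positive function $u$ and a metric $\gamma$ on $\Sigma$, put $Q(u,\gamma)=R_\gamma-2u^{-1}\Delta_\gamma u$. Let $u_0>0$ be a first eigenfunction of the Jacobi operator, and let $\gamma_0$ be the induced metric. Stability and the Gauss equation give $Q(u_0,\gamma_0)\ge R_g>0$.

Near $\Sigma=\{t=0\}$, write $g=u_t^2dt^2+\gamma_t$ with these initial values. The mean curvature $H$ of the level sets is $O(|t|)$. For a positive function $b(t)$, the metric $b^{-1}u_t^2dt^2+\gamma_t$ has scalar curvature
\begin{equation}\label{eq:stretch}
(1-b)\,Q(u_t,\gamma_t)+bR_g-b'H/u_t .
\end{equation}
Choose a logarithmic cutoff function $\chi(t)$ with small support, with $|t\chi'|$ small, and equal to $1$ on a closed interval $I$ around $0$. For $b=1-r\chi$, the quantity \eqref{eq:stretch} is positive for all $r\in[0,1)$.

By uniformisation, $\gamma_0=e^{2v}\gamma_*$ with $\gamma_*$ round of radius $1$. We have
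\[
\tfrac12e^{2\theta v}\,Q(u_0^\theta,e^{2\theta v}\gamma_*)=1-\theta\Delta_*(v+\log u_0)-\theta^2|d\log u_0|_*^2 .
\]
This is concave in $\theta$ and positive at $\theta=0,1$. So $(u_0,\gamma_0)$ is joined to $(1,\gamma_*)$ inside the open set $\{Q>0\}$. Now deform the path $(u_t,\gamma_t)_{t\in I}$ within $\{Q>0\}$, keeping it fixed near $\partial I$. First reparametrise it to be constant near $0$. Then insert a detour to $(1,\gamma_*)$ and back, so that it equals $(1,\gamma_*)$ near $0$.

This is a compact family of paths, and $b=1-r$ is constant on $I$. By \eqref{eq:stretch}, all the corresponding metrics have PSC once $r$ is close enough to $1$. We increase $r$ to such a value, and then perform the deformation of paths. A linear change of $t$ gives the collar.
\end{proof}

\end{document}
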